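# Lower-dimensional tori at resonances of any multiplicity, for arbitrary analytic perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallavotti and Gentile proved that a resonant torus leaves behind a lower-dimensional invariant torus at a non-degenerate maximum of the averaged perturbation. We remove all hypotheses on the analytic perturbation. For a Kolmogorov non-degenerate system and almost every resonant torus of multiplicity $s$, at least $s+1$ analytic tori survive, for both signs of $\varepsilon$ and outside an exponentially thin set of $\varepsilon$. For every small $\varepsilon$ they survive for all frequencies outside a set whose measure tends to zero with $\varepsilon$.

## 1. Introduction

Consider a real analytic Hamiltonian
$$H=h(I)+\varepsilon f(\theta,I,\varepsilon),\qquad \theta=(\alpha,\beta)\in\mathbb T^r\times\mathbb T^s .$$
Let $O\subset\mathbb R^r$ be a closed ball, and let $I(\omega)$ be real analytic near $O$, with
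$$h'(I(\omega))=(\omega,0),\qquad \det h''(I(\omega))\neq0 .$$
For $\varepsilon=0$ the resonant torus $I=I(\omega)$ is foliated by $r$-dimensional tori. Put $f_0(\beta)=\langle f(\cdot,\beta,I(\omega),0)\rangle$, where $\langle\cdot\rangle$ is the mean over $\mathbb T^r$.

The model of Gallavotti and Gentile [GG] is $h=|I|^2/2$, $f=f(\theta)$. Their main theorem gives one surviving torus, for Diophantine $\omega$ and small $\varepsilon>0$, if $f_0$ has a non-degenerate maximum.

A long-standing conjecture says that for most resonant tori at least $s+1$ tori survive *any* perturbation. See [CG, §1], where it is stated for convex $h$, and [CKLY, KP]. The best results I know of are the following.

* The conjecture holds for convex $h$ when $r=1$ (Bernstein–Katok [BK]) and when $s=1$ (Cheng [C1, C2]).
* For general $r,s$, tori are known to persist at non-degenerate critical points of $f_0$ [Tre, CKLY, LY, GG2, Ge], and under a non-degenerate Hessian condition at a higher order in $\varepsilon$ (Qian–Li–Yang [QLY]).
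* For general $s$ without non-degeneracy of $f$, one torus is obtained in two special settings. Corsi–Gentile [CG] treat time-reversible forced systems. Trujillo [Tru] treats a class of non-convex $h$ with opposite signs in the tangential and normal directions. Neither covers the model of [GG].

### Results

Write $|\nu|=\sum|\nu_i|$, $\partial_\omega=\omega\cdot\partial_\psi$ and $\|v\|_\sigma=\sum_\nu|v_\nu|e^{\sigma|\nu|}$. Given $\sigma>0$, a *surviving torus* is a real invariant torus
$$\alpha=\psi+a(\psi),\quad \beta=\beta_0+b(\psi),\quad I=I(\omega)+Y(\psi),\qquad \dot\psi=\omega,$$
with $\langle a\rangle=\langle b\rangle=0$ and $\|a\|_\sigma+\|b\|_\sigma+\|Y\|_\sigma\le|\varepsilon|^{1/3}$. Call $(\omega,\varepsilon)$ *bad* if there are fewer than $s+1$ distinct surviving tori.

**Theorem A.** *For all $r,s\ge1$ and every real analytic $f$ there is $\sigma>0$ such that:*

1. *The measure of $\{\omega\in O:(\omega,\varepsilon)\text{ is bad}\}$ tends to $0$ as $\varepsilon\to0$.*
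2. *For almost every $\omega\in O$ there is $\kappa>0$ such that, for small $\delta$, the bad $\varepsilon\in(-\delta,\delta)$ have measure at most $\exp(-\delta^{-\kappa})$.*
3. *For almost every $\omega$ and every strict local extremum $\beta_*$ of $f_0$, however degenerate, there is a surviving torus with $\beta_0\to\beta_*$ as $\varepsilon\to0$ outside a set as in 2.*

Part 1 proves the conjecture, without convexity. The case $f_0\equiv0$ is included. I do not claim existence for every Diophantine $\omega$ and every small $\varepsilon$ simultaneously, which [GG] obtain in their non-degenerate hyperbolic case.

Theorem A follows from a general principle: for almost every frequency, formal solvability implies solvability. Let $U\subset\mathbb R^n$ be a closed ball and let $X$ be real analytic near $\mathbb T^r\times U\times O\times\{0\}$. Consider
$$\partial_\omega u=\eta X(\psi,u,\omega,\eta).\tag{1}$$
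A *formal solution* is a series $\hat u=\sum_{k\ge0}u_k(\psi)\eta^{k/p}$ satisfying (1), with real analytic coefficients and constant $u_0\in U$. Let
$$DC_\gamma=\{\omega\in\mathbb R^r:|\omega\cdot\nu|\ge\gamma|\nu|^{-r}\ \text{for all }\nu\ne0\}.$$

**Theorem B.** *There are $\sigma>0$ and, for each $\gamma>0$, a null set $N_\gamma$ with the following property. Let $\hat u$ be a formal solution at $\omega_0\in(O\cap DC_\gamma)\setminus N_\gamma$. Then there are a ball $B$ about $\omega_0$, constants $\eta_0,\kappa,C>0$, a continuous family $u(\cdot\,;\omega,\eta)$ indexed by $(B\cap DC_\gamma)\times(0,\eta_0)$, and a Borel set $\mathcal E$ of indices, such that:*

* *(a) $\|u-\langle u\rangle\|_\sigma\le C\eta$, and $u$ is a real solution of (1) when $(\omega,\eta)\notin\mathcal E$.*
* *(b) For small $\delta$, the sets $\{\eta<\delta:(\omega,\eta)\in\mathcal E\}$ (for each $\omega$) and $\{\omega:(\omega,\delta)\in\mathcal E\}$ have measure at most $\exp(-\delta^{-\kappa})$.*
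* *(c) $\langle u\rangle$ has an asymptotic Puiseux expansion in $\eta$ with coefficients continuous in $\omega$. The family can be chosen so that any prescribed finite set of coefficients is, at $\omega_0$, arbitrarily close to that of $\langle\hat u\rangle$.*

### Method and credits

A formal solution gives a solution up to a finite-dimensional obstruction that is flat in $\eta$. Without non-degeneracy, the implicit function theorem cannot remove this obstruction. We show that it is zero. For almost every $\omega_0$, flatness extends to all nearby non-resonant frequencies (§4). These include frequencies whose small divisors cluster in widely separated annuli, and for them flatness forces smallness at finite $\eta$ (§6). Continuity in $\omega$ finishes the argument.

Counterterms go back to Moser [Mo], and the use of $\bar\partial$-estimates follows Dyn'kin [Dy]. Lemma 3 adapts an argument of Marmi–Sauzin and Carminati–Marmi–Sauzin [MS, CMS]. The Jacobian argument in §4 is modelled on Artin approximation [Ar]. That formal degeneracy can force true degeneracy appears, at fixed frequency, in [EFK].

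Besides textbook results, we use the curve selection lemma for semianalytic sets and the following theorem.

**Formal real Nullstellensatz** (see [Ru, Ch. IV]). *Let $e,F_1,\dots,F_k\in\mathbb R[[x_1,\dots,x_n]]$. Suppose $e$ vanishes on every arc $x(t)\in(t\mathbb R[[t]])^n$ on which all $F_i$ vanish. Then $e^{2m}+\sum a_j^2\in(F_1,\dots,F_k)$ for some $m\ge1$ and some series $a_j$.*

In §§2–6 we fix $\gamma$ and put $\phi(k)=\gamma'e^{-k^{1/4}}$, with $\gamma'>0$ so small that $8\phi(k)\le\gamma k^{-r}$ for all $k\geq1$. The letters $c,C$ denote positive constants. Smoothness and the symbol $D$ refer to real variables, while $\partial,\bar\partial$ are Wirtinger derivatives.

## 2. A counterterm theorem

Choose $\sigma>0$ so that $X$ is holomorphic and bounded for $|\operatorname{Im}\psi_j|<3\sigma$ and $(u,\omega,\eta)$ in a complex neighbourhood of $U\times O\times\{0\}$. Let $U',O'$ be smaller convex complex neighbourhoods of $U,O$, invariant under conjugation. The parameters are
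$$\mathbf p=(\omega,x,\Lambda,\eta),\qquad \omega\in O',\quad x\in U',\quad \Lambda\in\mathbb C^{n\times n},\ \|\Lambda\|<1,\quad |\eta|<\eta_1 .$$
The unknown $P=(v,W,\mu,M)$ consists of a vector function $v$ with $\langle v\rangle=0$, a matrix function $W$ with $\langle W\rangle=1$, a constant vector $\mu$ and a constant matrix $M$. With $X$ evaluated at $u=x+v$, define $E(P)=(E_1,E_2)$ by
$$E_1=\partial_\omega v-\eta X-Mv-\mu,\qquad E_2=\partial_\omega W-(\eta\,\partial_uX+M)W+W\Lambda .$$
Let $d_\nu$ be the smallest singular value of $i\omega\cdot\nu-(\Lambda\oplus\operatorname{ad}_\Lambda)$, and set
$$K(\mathbf p)=\min\{|\nu|:\nu\ne0,\ d_\nu<\phi(|\nu|)\}\in\mathbb N\cup\{\infty\}.$$

**Proposition 1.** *For small $\eta_1$ there is a smooth map $P(\mathbf p)$, with all derivatives bounded in $\|\cdot\|_\sigma$, such that $P=(0,1,0,\Lambda)$ at $\eta=0$ and*
$$\|E(P)\|_0+\|D^k\bar\partial P\|_\sigma\le C_ke^{-\sqrt{K(\mathbf p)}}\qquad(k\ge0).$$

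*Proof.* We work on a slightly larger parameter domain. For $\sigma'\le2\sigma$ the norms $\|\cdot\|_{\sigma'}$ are algebra norms, and $v\mapsto X(\cdot,x+v,\omega,\eta)$ is holomorphic and uniformly bounded on a fixed ball. Put
$$K_j=2^jK_0,\qquad\delta_j=e^{-K_j^{2/3}},\qquad\sigma_j=\sigma(1+2^{-j/4}),$$
$$\mathcal U_j=\{\mathbf p:d_\nu>\tfrac12\phi(|\nu|)\text{ for }0<|\nu|\le K_j\}.$$
Take $K_0$ large, and then $\eta_1$ so small that $P_0=(0,1,0,\Lambda)$ satisfies $\|E(P_0)\|_{\sigma_0}\le\delta_0$. We construct trigonometric polynomials $P_{j+1}$, holomorphic on $\mathcal U_j$, with
$$\|P_{j+1}-P_j\|_{\sigma_j}\le\delta_j^{0.9},\qquad\|E(P_{j+1})\|_{\sigma_{j+1}}\le\delta_{j+1}.\tag{2}$$

Write $P_j=(v,W,\mu,M)$ and add the correction $(W\xi,W\Xi,\mu',M')$. Up to terms quadratic in the correction, the new errors are
$$W[(\partial_\omega-\Lambda)\xi-R_1]+E_2\xi,\qquad W[(\partial_\omega-\operatorname{ad}_\Lambda)\Xi-R_2]+E_2\Xi,$$
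where
$$R_1=W^{-1}(\mu'+M'v-E_1),\qquad R_2=W^{-1}\big((M'+\eta\,\partial_u^2X[W\xi])W-E_2\big).$$
Let $\Gamma_1,\Gamma_2$ invert $\partial_\omega-\Lambda$ and $\partial_\omega-\operatorname{ad}_\Lambda$ on the modes $0<|\nu|\le K_j$, and annihilate all other modes. Their norms are at most $C/\phi(K_j)$. If we give up $\sigma/2$ of the strip, their norms are bounded independently of $j$ and $K_0$.

Set $\xi=\xi_0+\Gamma_1R_1$ and $\Xi=\Xi_0+\Gamma_2R_2$. Determine the constants $(\xi_0,\Xi_0,\mu',M')$ from the affine system
$$\langle W\xi\rangle=0,\quad\langle W\Xi\rangle=0,\quad\Lambda\xi_0+\langle R_1\rangle=0,\quad\operatorname{ad}_\Lambda\Xi_0+\langle R_2\rangle=0 .$$
By the second bound on the $\Gamma_i$, its constant term is $O(\delta_j)$, and its linear part differs by $O(\|v\|_\sigma+\|W-1\|_\sigma+|\eta|)$ from the invertible map
$$(\xi_0,\Xi_0,\mu',M')\mapsto(\xi_0,\ \Xi_0,\ \Lambda\xi_0+\mu',\ \operatorname{ad}_\Lambda\Xi_0+M').$$
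This difference is small by the earlier instances of (2). So the system has a unique solution, of size $O(\delta_j)$.

The correction is therefore $O(\phi(K_j)^{-2}\delta_j)$. The square brackets above reduce to the Fourier tails $|\nu|>K_j$ of $-R_i$. Hence the new error is at most $C\delta_j^{1.8}+Ce^{-cK_j^{3/4}}\le\delta_{j+1}$. This proves (2). All corrections vanish at $\eta=0$.

The function $d_\nu$ is $C|\nu|$-Lipschitz. Mollifying at scale $c\phi(K_j)/K_j$ gives a cutoff $\chi_j(\omega,\Lambda)$ that equals $1$ near
$$\{d_\nu\ge\phi(|\nu|)\text{ for }0<|\nu|\le K_j\}$$
and whose support stays at distance $c\phi(K_j)/K_j$ from the set where an inequality defining $\mathcal U_j$ fails. Put
$$P=P_0+\sum_j\chi_j(P_{j+1}-P_j).$$
By Cauchy's estimates the $j$-th term has $C^k$ norm at most $C_k\delta_j^{1/2}$. Let $J$ be the first index with $K_J\ge K(\mathbf p)$. Near $\mathbf p$, the map $P$ is the holomorphic map $P_J$ plus a tail of $C^k$ norm $O(\delta_J^{1/2})$. This gives the estimate. If $K(\mathbf p)=\infty$, the same holds for every $J$. ∎

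## 3. The obstruction equations

Let $\hat u$ be a formal solution at $\omega_0\in O\cap DC_\gamma$. Put $\eta=t^p$ and $\hat x=\langle\hat u\rangle$. The equation
$$\partial_{\omega_0}\hat W=\eta\,\partial_uX(\psi,\hat u,\omega_0,\eta)\hat W-\hat W\hat\Lambda,\qquad\langle\hat W\rangle=1,$$
has a formal solution with $\hat W=1+O(t)$ and $\hat\Lambda=O(t)$ independent of $\psi$. Indeed, at order $k$ the mean of the equation determines $\Lambda_k$, and the remaining modes determine $W_k$.

By Puiseux's theorem, after replacing $p$ by a multiple, the eigenvalues of $\hat\Lambda/t$ lie in $\mathbb C[[t]]$. An eigenvector can be scaled to belong to a basis of $\mathbb C[[t]]^n$. By induction on $n$,
$$\hat\Lambda=t\hat S\hat T\hat S^{-1},\qquad\hat S\in GL_n(\mathbb C[[t]]),\quad\hat T\text{ upper triangular over }\mathbb C[[t]].$$

Let $\hat z\in\mathbb R[[t]]^N$ list the components of $\hat x$, together with the real and imaginary parts of:

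* the entries of $\hat S$;
* the entries of $\hat T$ above the diagonal;
* the *distinct nonzero* diagonal entries of $\hat T$.

Then $\hat x=x(\hat z)$, $\hat S=S(\hat z)$ and $\hat T=T(\hat z)$ for linear maps $x,S,T$ on $\mathbb C^N$ with coefficients in $\mathbb Z[i]$. Let $\mathcal L$ consist of the nonzero linear forms among $T_{jj}$ and $T_{jj}-T_{kk}$, and of the forms with conjugate coefficients. By construction,
$$\ell(\hat z)\neq0\quad\text{for all }\ell\in\mathcal L.\tag{3}$$

Let $\mathcal Z\ni\hat z(0)$ be a small complex ball with rational real centre and rational radius. For small rational $t_1$, define on $O'\times\mathcal Z\times\{|t|<t_1\}$
$$\mathbf p(\omega,z,t)=(\omega,\ x(z),\ tS(z)T(z)S(z)^{-1},\ t^p).$$
As $\omega_0$ and $\hat u$ vary, *only countably many such maps occur*.

Let $K=K(\omega,z,t)$ be the smaller of $K(\mathbf p(\omega,z,t))$ and $K(\mathbf p(\bar\omega,\bar z,\bar t))$. Put
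$$\mathcal D=\{\omega\in O':|\omega\cdot\nu|\ge2\phi(|\nu|)\ \forall\nu\neq0\},$$
$$\mathcal D_{\mathbb R}=\{\omega\in O'\cap\mathbb R^r:|\omega\cdot\nu|\ge4\phi(|\nu|)\ \forall\nu\ne0\}.$$
If $\omega\in\mathcal D$ and $K<\infty$, there is $\nu$ with $|\nu|=K$ and
$$\phi(K)\le|\omega\cdot\nu|\le C|t|,\qquad\min_{\ell\in\mathcal L\cup\{0\}}|i\omega\cdot\nu-t\ell(z)|\le Ce^{-cK^{1/4}}.\tag{4}$$
The first part follows from $d_\nu\ge|\omega\cdot\nu|-C|t|$. The second holds because the determinant of $i\omega\cdot\nu-(\Lambda\oplus\operatorname{ad}_\Lambda)$ is $O(d_\nu)$. In particular, $K=\infty$ when $\omega\in\mathcal D$ and $t=0$.

Write $g^*(\omega,z,t)=\overline{g(\bar\omega,\bar z,\bar t)}$. Call $g$ *admissible* if $g=g^*$, $g$ is smooth with bounded derivatives, and $|D^k\bar\partial g|\le C_ke^{-\sqrt K}$ for all $k$. Admissible functions form a ring closed under $\partial_z$. Put
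$$\hat g(\omega,z,t)=\sum_kg_k(\omega,z)t^k,\qquad g_k=\partial_t^kg(\omega,z,0)/k!.$$
Formal series are substituted for $z$ by Taylor expansion with $\partial_z$. For $\omega\in\mathcal D$, $\bar\partial g$ vanishes to infinite order at $t=0$. So for a polynomial $z(t)$, the full Taylor series of $g(\omega,z(t),t)$ in $(t,\bar t)$ is $\hat g(\omega,z(t),t)$.

Compose the map $P$ of Proposition 1 with $\mathbf p$. Let $G$ be the admissible vector whose components are

* $(g+g^*)/2$ and $(g-g^*)/2i$, for each entry $g$ of $\mu$ and $M$;
* $(g-g^*)/2i$, for each entry $g$ of $v|_{\psi=0}$.

**Lemma 2.** *(a) If $G=0$ and $K=\infty$ at a real point $(\omega,z,t)$ with $\omega\in DC_\gamma$, then $u=x(z)+v$ is a real solution of (1).*

*(b) $\hat G(\omega_0,\hat z,t)=0$.*

*Proof.* (a) We have $E=0$ and $\mu=M=0$, so $u$ solves (1). The function $\tau\mapsto u(\omega\tau)$ solves a real differential equation and has a real initial value. So it is real, and $u$ is real by density.

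(b) At $\omega_0$, (4) gives $K\ge c|t|^{-1/r}$, so $E(P)$ is flat in $t$. Hence the Taylor series of $P$ along $\hat z$ solves $E=0$ formally, with constant term $(0,1,0,0)$. Such a solution is unique: at order $k$ the equations prescribe $\partial_{\omega_0}v_k-\mu_k$ and $\partial_{\omega_0}W_k-M_k$, and $v_k,W_k$ have mean zero. So the series equals $(\hat u-\hat x,\hat W,0,0)$. Since $\hat u$ and $\hat z$ are real, (b) follows. ∎

## 4. Formal solutions come in families

Call a smooth function of $\omega$, and possibly of other complex variables, *monogenic* if its $\bar\partial$ vanishes wherever $\omega\in\mathcal D$. Put
$$\Omega=\{\omega\in\mathcal D_{\mathbb R}:|\omega-\omega_0|\le\rho\}.$$

**Lemma 3.** *Let $b(\omega)$ be monogenic on the complex ball $\{|\omega-\omega_0|<6\rho\}\subset O'$. If $b$ vanishes on a subset of $\Omega$ of positive measure, it vanishes on $\Omega$.*

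*Proof.* Let $\omega_1\in\Omega$. By polar coordinates, some real line $\omega_1+\mathbb R\xi$, with $|\xi|=1$, meets that subset in positive length. The set $A=\{x\in[-2\rho,2\rho]:\omega_1+x\xi\in\mathcal D_{\mathbb R}\}$ is closed and contains $0$. If $x'\in A$ and $|x-x'|\le y$, then
$$4\phi(|\nu|)\le|(\omega_1+x'\xi)\cdot\nu|\le\sqrt2\,|(\omega_1+(x+iy)\xi)\cdot\nu| .$$
So $b(\omega_1+(x+iy)\xi)$ is holomorphic in the domain $|x|<2\rho$, $\operatorname{dist}(x,A)<y<3\rho$. This is a Jordan domain with rectifiable boundary. The function is continuous on its closure and vanishes on a boundary set of positive length. By the Riesz–Privalov uniqueness theorem it is zero. Thus $b(\omega_1)=0$. ∎

**Proposition 4.** *There is a null set $N_\gamma$, independent of $\hat u$, such that the following holds if $\omega_0\notin N_\gamma$. There exist $\rho>0$, a splitting of coordinates $z=(z',z'')$, an admissible vector $g$ with as many components as $z'$, and a formal series $\check z(\omega,t)$ with these properties.*

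1. *The coefficients of $\check z$ are smooth and real for real $|\omega-\omega_0|\le\rho$, $\check z(\omega,0)\in\mathcal Z$, and $\check z''$ is a polynomial in $t$.*
2. *For all $\omega\in\Omega$, $\hat G$ and $\hat g$ vanish along $\check z$.*
3. *Along $\check z$, the function $\Delta=\det\partial_{z'}g$ and each $\ell\in\mathcal L$ have finite orders in $t$ that do not depend on $\omega\in\Omega$.*

*Any prescribed finite set of coefficients of $\check z(\omega_0,t)$ can be made arbitrarily close to that of $\hat z$.*

*Proof.* **Step 1: reduction to a finite jet.** Let $\mathcal A$ be the countable $\mathbb Q$-algebra generated by $t$, the coordinates $z_i$, and the components of $G$ with all their $\partial_z$-derivatives. Let $\mathfrak p\subset\mathcal A$ be the ideal of elements that vanish formally along $(\omega_0,\hat z)$. By Lemma 2 it contains the components of $G$.

Choose a vector $g$ of $d$ elements of $\mathfrak p$, and $d$ coordinates $z'$, such that $\Delta=\det\partial_{z'}g\notin\mathfrak p$, with $d$ maximal. (If $d=0$, put $\Delta=1$.) By maximality,
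$$\mathsf D_j\varphi:=\det\frac{\partial(g,\varphi)}{\partial(z',z''_j)}\in\mathfrak p\qquad\text{for all }\varphi\in\mathfrak p.\tag{5}$$
Let $m$ be the order of $\Delta$ along $\hat z$. Fix an integer $e$ greater than $m$, than the orders of the series (3), and than the orders of the prescribed coefficients.

Let $\zeta(t)$ be a general $\mathbb C^N$-valued polynomial of degree less than $e+m$, with $\zeta(0)\in\mathcal Z$. We identify it with its list of coefficients. Let $\zeta^0$ be the corresponding truncation of $\hat z$, and let $\Delta_m(\omega,\zeta)$ be the coefficient of $t^m$ in $\hat\Delta(\omega,\zeta(t),t)$. If $A$ is the adjugate of $\partial_{z'}\hat g$ at $\zeta(t)$, then
$$A\,\hat g(\zeta'+t^ew,\zeta'')=A\,\hat g(\zeta)+t^e\hat\Delta(\zeta)\,w+O(t^{2e}).\tag{6}$$
Discard the terms of order less than $e+m$ and divide by $t^{e+m}$. At $t=0$ the result is affine in $w$, with linear part $\Delta_mw$. Where $\Delta_m\ne0$, it therefore has a unique formal zero $w(t)$. Put $Z(\omega,\zeta,t)=(\zeta'+t^ew,\zeta'')$.

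Let $\mathcal B$ be the $\mathbb Q$-algebra generated by the coordinates of $\zeta$, by $1/\Delta_m$, and by the functions $\varphi_k(\omega,\zeta(0))$ with $\varphi\in\mathcal A$. It is countable and closed under $\partial_\zeta$. Its elements are monogenic and commute with conjugation. It contains all coefficients of $\hat\varphi(\omega,Z,t)$ for $\varphi\in\mathcal A$.

At $(\omega_0,\zeta^0)$ the discarded terms are zero. So $Z^0=Z(\omega_0,\zeta^0,t)$ satisfies $\hat g(Z^0)=0$ and $Z^0\equiv\hat z\bmod t^e$. We claim that *all of $\mathfrak p$ vanishes along $Z^0$*.

Let $y$ be an indeterminate and put $z''(y)=\hat z''+y((\zeta^0)''-\hat z'')$. The argument of (6), over $\mathbb R[y][[t]]$, gives a unique $z'(y)\equiv\hat z'\bmod t^e$ with $\hat g(z(y))=0$. By uniqueness, $z(0)=\hat z$ and $z(1)=Z^0$. Cramer's rule gives
$$\hat\Delta(z(y))\,\frac{d}{dy}\hat\varphi(z(y))=\sum_j\frac{dz''_j}{dy}\,\widehat{\mathsf D_j\varphi}(z(y)),$$
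and $\hat\Delta(z(y))$ is $t^m$ times a unit. If $y^k$ divides $\hat\varphi(z(y))$ for all $\varphi\in\mathfrak p$, then by (5) so does $y^{k+1}$. The hypothesis holds for $k=1$. Hence $\hat\varphi(z(y))=0$, which proves the claim.

**Step 2: countably many jets suffice.** Let $\mathfrak q\subset\mathcal B$ be the ideal of functions vanishing at $(\omega_0,\zeta^0)$. Choose as many $b_1,\dots,b_{d'}\in\mathfrak q$ as possible with independent $\zeta$-differentials at that point. At $\omega=\omega_0$, their common real zeros near $\zeta^0$ form a connected analytic manifold $\mathcal M$. It is a graph over some of the coordinates, which we call free.

As in (5), the derivative of $b|_{\mathcal M}$, for $b\in\mathfrak q$, in a free coordinate is an element of $\mathfrak q$ divided by a nonvanishing minor. By the same induction, every $b\in\mathfrak q$ vanishes on $\mathcal M$ to infinite order at $\zeta^0$. By analyticity it vanishes on $\mathcal M$.

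Choose $\zeta^1\in\mathcal M$ close to $\zeta^0$, with rational free coordinates. Fix these coordinates and solve $b_1=\dots=b_{d'}=0$ by the smooth implicit function theorem. This gives $\zeta(\omega)$ on a complex neighbourhood of $\omega_0$, with $\zeta(\omega_0)=\zeta^1$. It is monogenic because the differentials of the $b_i$ are complex linear over $\mathcal D$. By uniqueness it is real for real $\omega$ near $\omega_0$.

As $\omega_0$ and $\hat u$ vary, only countably many such systems of equations occur. The regular solutions of each system are covered by countably many local graphs. So we may take $\zeta(\cdot)$ from a countable family fixed in advance.

**Step 3: the null set.** Consider the countably many monogenic functions $b(\omega,\zeta(\omega))$, $b\in\mathcal B$, that arise in this way. For each, take its zero set in $DC_\gamma$, and put into $N_\gamma$ those points of the zero set near which it has measure zero. Then $N_\gamma$ is null.

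Let $\omega_0\notin N_\gamma$, and choose $\rho$ so that $\zeta(\omega)$ is defined for $|\omega-\omega_0|<6\rho$. By Lemma 3, $b(\omega,\zeta(\omega))=0$ on $\Omega$ for every $b\in\mathfrak q$.

Put $\check z=Z(\omega,\zeta(\omega),t)$. Properties 1 and 2 follow. The coefficients of $\hat\Delta(Z)$ and $\ell(Z)$ below the original orders lie in $\mathfrak q+i\mathfrak q$, so they vanish on $\Omega$. The leading coefficients stay nonzero if $|\zeta^1-\zeta^0|$ and $\rho$ are small. This gives property 3. The last assertion holds because $\check z(\omega_0,t)\equiv\zeta^1\bmod t^e$. ∎

## 5. A flat obstruction

Assume $\omega_0\notin N_\gamma$. We now solve $g=0$ exactly. For a function of $(\omega,t)$ write
$$[\varphi]=\sup_\Omega\big(|\varphi|+|t||D_t\varphi|\big)+\operatorname{Lip}_\Omega\varphi ,$$
where the Lipschitz constant is taken in $\omega$ at fixed $t$.

Let $z_k$ be the truncation of $\check z$ at a large order $k>2m$, and let $R=g(\omega,z_k,t)$. This function is smooth in $(\omega,t)$, and its Taylor polynomial of degree $k$ in $(t,\bar t)$ vanishes for $\omega\in\Omega$. Taylor's integral formula gives $[R]\le C|t|^{k+1}$.

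Write $g(\omega,z_k+(\xi,0),t)=R+\mathcal J\xi$, where $\mathcal J(\omega,\xi,t)$ is the real Jacobian in $z'$ averaged along the segment. For $|\xi|\le|t|^{m+1}$ we have
$$\mathcal J=\partial_{z'}g(\omega,z_k,t)+O(|t|^{m+1}).$$
The first term has determinant of size $|t|^m$, so $\|\mathcal J^{-1}\|\le C|t|^{-m}$. Hence $\xi\mapsto-\mathcal J^{-1}R$ is a contraction of that ball for small $t\neq0$. Its fixed point gives a solution $z(\omega,t)$ of $g=0$ with
$$[z-z_k]\le C_k|t|^{k+1-2m}.\tag{7}$$
By uniqueness, different $k$ give the same solution for small $t$, and $z$ is real for real $t$.

For $\omega\in\Omega$ and $|t|\le t_0$ put
$$F(\omega,t)=G(\omega,z(\omega,t),t),\qquad\lambda_\ell(\omega,t)=t\,\ell(z(\omega,t)),$$
and evaluate $K$ at $z(\omega,t)$. By (7) and Proposition 4, $F$ is continuous, and
$$F=O(|t|^k)\quad\text{for every }k,\tag{8}$$
$$\lambda_\ell=a_\ell(\omega)\,t^{m_\ell}e^{r_\ell(\omega,t)},\qquad m_\ell\ge1,\qquad[r_\ell]\le C|t|,\tag{9}$$
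with $a_\ell$ Lipschitz and nowhere zero.

Apply $\bar\partial_t$ to $g(\omega,z(\omega,t),t)=0$. Since $z''$ is holomorphic in $t$ and $D_tz$ is bounded, we get $|\bar\partial_tz|\le C|t|^{-m}e^{-\sqrt K}$. By (4), $|t|\ge c\phi(K)$ when $K<\infty$. Therefore
$$|\bar\partial_tF|\le Ce^{-\sqrt K/2}.\tag{10}$$

## 6. The obstruction vanishes

**Proposition 5.** *Let $\rho$ and $t_0$ be small enough. Suppose $\omega_*\in DC_\gamma$, $|\omega_*-\omega_0|<\rho$, $0<t_*<t_0/9$, and*
$$\left|\frac{\lambda_\ell(\omega_*,t_*)}{i\omega_*\cdot\nu}-1\right|\ge e^{-|\nu|^{1/6}}\qquad(\nu\ne0,\ \ell\in\mathcal L).\tag{11}$$
*Then $K=\infty$ and $F=0$ at $(\omega_*,t_*)$.*

*Proof.* We treat one component of $F$, and may assume $|F|\le1/2$.

**Step 1: holes.** Put $e_\nu=e^{-|\nu|^{1/5}}$. Fix $\gamma''\in(0,1]$ with $\gamma''e_\nu\le\frac12\gamma|\nu|^{-r}$ for all $\nu\neq0$. We use only frequencies $\omega\in\Omega$ that satisfy $|\omega\cdot\nu|\ge\gamma''e_\nu$. For these, define the *holes of order $|\nu|$* by
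$$\mathcal H_{\nu\ell}=\Big\{|t|\le t_0:\Big|\frac{\lambda_\ell(\omega,t)}{i\omega\cdot\nu}-1\Big|\le e_\nu\Big\}.$$
The inequality $|\omega\cdot\nu|\le Ct_0$ forces $|\nu|\ge\nu_0$, where $\nu_0\to\infty$ as $t_0\to0$. So nonempty holes have order at least $\nu_0$. For such orders, $Ce^{-c|\nu|^{1/4}}\le e_\nu|\omega\cdot\nu|$. By (4), *a point with $K<\infty$ lies in a hole of order $K$*. In particular, (11) implies $K=\infty$ at $(\omega_*,t_*)$.

We use the coordinate $w=\log t$, lifting sets periodically. By (9), $\log\lambda_\ell-m_\ell w$ has differential $O(t_0)$, so $\log\lambda_\ell$ is bi-Lipschitz in $w$. Consequently:

**(G)** For real $x\neq0$ and $\varsigma\le1/2$, the set $|\lambda_\ell/(ix)-1|\le\varsigma$ is covered, modulo $2\pi i$, by $m_\ell$ discs of radius $C\varsigma$ in the $w$-plane.

On $\mathcal H_{\nu\ell}$ we have $|\cos\arg\lambda_\ell|\le e_\nu$. Choose $\varphi_0\in(1,2)$ with $\operatorname{Re}(a_\ell(\omega_0)e^{im_\ell\varphi_0})\neq0$ for all $\ell$. For small $\rho$, $t_0$ and $c_0\le1$, the sector $|\arg t-\varphi_0|<c_0$ meets no hole. So $F$ is holomorphic there.

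**Step 2: two tools.** Let $\mathcal C$ be the Cauchy transform on the disc $|t|\le t_0$. It is a right inverse of $\bar\partial$ and maps bounded functions boundedly to continuous ones. Let $\mu_Q$ equal $\bar\partial_tF$ off the holes of order at most $Q$, and zero on them. Then $F_Q=F-\mathcal C\mu_Q$ is holomorphic off those holes. By (10), for large $Q$,
$$|F-F_Q|\le Ce^{-\sqrt Q/2},\qquad|F_Q|\le1 .\tag{12}$$

Next, let $\Phi$ be holomorphic with $|\Phi|\le1$ on an open set $A$ of the $w$-plane. Put $d(w)=\min(c_0,\operatorname{dist}(w,\partial A))$ and
$$\mathcal N(w)=-\log\sup\{|\Phi(w')|:|w'-w|\le d(w)/4\}.$$
The three-circles theorem with radii $d/4,d/2,d$ gives $\mathcal N(w')\ge\mathcal N(w)/2$ whenever $|w'-w|\le d(w)/10$. So along any path in $A$,
$$\mathcal N(\text{end})\ge\mathcal N(\text{start})\,\exp\Big(-C-C\int\frac{|dw|}{d(w)}\Big).\tag{13}$$

**Step 3: special frequencies.** Let $L=\prod_\ell m_\ell$ and $J=rL$. For a large integer $q$ put
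$$Q_j=\exp\big((\log q)^{j+2}\big)\quad(0\le j\le J+1),\qquad\delta=1/Q_{J+1}.$$
As $q\to\infty$, each term of the list $q,Q_0,\dots,Q_{J+1}$ exceeds every fixed power of the preceding one. Below, constants do not depend on $q$.

Choose $\mathsf n\in\mathbb Z^r$ with $|\mathsf n/q-\omega_*|_\infty\le1/q$, and set
$$\omega_q=\frac{\mathsf n}q+(\delta^L,\delta^{2L},\dots,\delta^{rL})+\omega',\qquad\omega'\in[0,\delta^{(r+1)L}]^r .$$
For $0<|\nu|\le q^{1/(r+2)}$ we have $|\omega_q\cdot\nu|\ge\frac12\gamma|\nu|^{-r}$. Choose $\omega'$ so that $|\omega_q\cdot\nu|\ge e_\nu$ for all larger $\nu$. This is possible because the excluded proportion of the cube is at most
$$C\delta^{-(r+1)L}\sum_{|\nu|>q^{1/(r+2)}}e_\nu\longrightarrow0 .$$
Thus $\omega_q\in\Omega$, Step 1 applies to $\omega_q$, and $\omega_q\to\omega_*$. From now on $\omega=\omega_q$.

Let $0<|\nu|\le Q\le Q_J$. If $\mathsf n\cdot\nu\ne0$, then $|\omega_q\cdot\nu|\ge1/(2q)$. If $\mathsf n\cdot\nu=0$ and $i$ is the first index with $\nu_i\ne0$, then
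$$\tfrac12\delta^{iL}\le|\omega_q\cdot\nu|\le2Q\delta^{iL}.$$
On a hole, $|t|^{m_\ell}$ is comparable to $|\omega_q\cdot\nu|$. Since $m_\ell$ divides $L$, all holes of order at most $Q$ lie in
$$\{|t|\ge c/q\}\ \cup\ \bigcup_{j=1}^J\{c\delta^j\le|t|\le CQ\delta^j\}.\tag{14}$$

Put $R_j=\delta^j/q^2$. We prove, for $j=J,J-1,\dots,0$, that
$$|F|\le\exp(-Q_j^{1/5})\quad\text{on }R_j/2\le|t|\le2R_j.\tag{15}$$

**Step 4: the case $j=J$.** Let $Q=Q_J$ and $k=\lceil Q^{2/9}\rceil$. Where $\mu_Q\ne0$, we have $Q<K<\infty$ and $|t|\ge c\phi(K)$. Since $\frac29+\frac14<\frac12$,
$$|\mu_Q/t^k|\le Ce^{-\sqrt K/2}\big(Ce^{K^{1/4}}\big)^k\le1 .$$
By (8), $F/t^k$ is continuous at $0$. By (14), $F/t^k-\mathcal C(\mu_Q/t^k)$ is therefore holomorphic on a disc of radius $R=c\delta^J$. The maximum principle gives $|F|\le C(|t|/R)^k$ there. This implies (15) for $j=J$.

**Step 5: from $j$ to $j-1$.** Let $Q=Q_{j-1}$ and $R'=\delta^jQ^2$. Apply (13) to $F$ in the sector, along the ray $\arg t=\varphi_0$ from radius $R_j$ to radius $R'$. At the endpoint,
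$$\mathcal N\ge Q_j^{1/5}(qQ)^{-C}\ge Q .$$
By (12), $|F_Q|\le e^{-\sqrt Q/3}$ on the $w$-disc of radius $c_0/4$ about this endpoint.

By (14), $F_Q$ is holomorphic in the annulus $CQ\delta^j<|t|<c\delta^{j-1}/q$. Applying (13) around the circle $|t|=R'$ gives $|F_Q|\le e^{-c\sqrt Q}$ on the whole circle. The three-circles theorem in the annulus then gives
$$|F_Q|\le\exp\Big(-\frac{c\sqrt Q}{\log(1/\delta)}\Big)\qquad\text{for }R'\le|t|\le2R_{j-1}.$$
Here $R'<R_{j-1}/2$ and $\log(1/\delta)=(\log q)^{J+3}$. With (12), this proves (15) for $j-1$.

**Step 6: reaching $t_*$.** We use $F_{Q_0}$, and consider the holes of order at most $Q_0$ that meet $|t|\ge q^{-3}$. They have $\mathsf n\cdot\nu\ne0$. Call such a hole *low* if $|\nu|\le(\frac12\log q)^6$, and *high* otherwise.

For a high hole, $e_\nu\le q^{-5}$ and $\omega_q\cdot\nu=(k/q)(1+O(q^{-5}))$ for an integer $k$ with $0<|k|\le Cq$. By (G), the high holes are covered modulo $2\pi i$ by $O(q)$ discs of radius $Cq^{-5}$. Comparing areas, we find $w_q$ with $|w_q-\log t_*|\le1/q$ at distance at least $q^{-2}$ from these discs.

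For a low hole, $e^{-|\nu|^{1/6}}\ge q^{-1/2}$. Passing from $(\omega_*,t_*)$ to $(\omega_q,e^{w_q})$ multiplies the quotient in (11) by $1+O(|\nu|^{r+1}/q)$. So $w_q$ is at distance at least $ce^{-|\nu|^{1/6}}$ from the hole.

Enlarge each hole to its $(e_\nu+q^{-5})$-neighbourhood in the $w$-plane. Seen from $w_q$, the parts of the enlarged holes within distance $4$ subtend a total angle of at most
$$C\sum_{\nu_0\le|\nu|\le(\frac12\log q)^6}(e_\nu+q^{-5})e^{|\nu|^{1/6}}+Cq^{-2}.$$
The constant in front of the sum depends only on the $m_\ell$. So the angle is less than $\pi/8$ if $t_0$ is small and $q$ is large. Hence some segment from $w_q$ to the line $\operatorname{Im}w=\varphi_0$, with direction angle in $[\pi/2,3\pi/4]$, misses all enlarged holes.

Let a point $w$ of this segment be at distance $D$ from $\mathcal H_{\nu\ell}$. Then $D\ge e_\nu+q^{-5}$, and $|\cos\arg\lambda_\ell(w)|\le e_\nu+CD\le CD$. Therefore
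$$\frac1{d(w)}\le C+C\sum_\ell\frac1{q^{-5}+|\cos\arg\lambda_\ell(w)|}.$$
Along the segment, $\arg\lambda_\ell$ increases at a speed between $1/2$ and $C$. So $\int|dw|/d\le C\log q$ on the segment. The same bound holds on the ray $\arg t=\varphi_0$ from radius $R_0=q^{-2}$ to the end of the segment.

Apply (13) to $F_{Q_0}$ along this ray and then back along the segment. With (15) for $j=0$ and (12), we get
$$|F(\omega_q,e^{w_q})|\le C\exp\big(-Q_0^{1/5}q^{-C}\big)\longrightarrow0 .$$
By continuity, $F(\omega_*,t_*)=0$. ∎

### Proof of Theorem B

Take $u=x(z(\omega,t))+v$ with $\eta=t^p$, and let $\mathcal E$ be the set where (11) fails. Since $v$ is smooth and vanishes at $\eta=0$, we have $\|v\|_\sigma\le C\eta$. Proposition 5 and Lemma 2(a) complete (a). Part (c) follows from (7) and Proposition 4.

If (11) fails for $(\nu,\ell)$ at some $t\le T$, then $|\omega\cdot\nu|\le CT$, so $|\nu|\ge cT^{-1/r}$.

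* For fixed $\omega$, the values of $t$ at which it fails have measure at most $Ce^{-|\nu|^{1/6}}$, by (G).
* For fixed small $t$, $\lambda_\ell$ is $\frac12$-Lipschitz in $\omega$, by (9). So on each line parallel to $\nu$, the frequencies at which it fails form a set of diameter at most $Ce^{-|\nu|^{1/6}}$.

Summing over $\nu$ and $\ell$ bounds both measures by $C\exp(-cT^{-1/(6r)})$. This gives (b). ∎

## 7. Formal tori and the proof of Theorem A

It suffices to treat $\varepsilon>0$, since we may replace $f(\theta,I,\varepsilon)$ by $-f(\theta,I,-\varepsilon)$.

Fix a Diophantine $\omega$. With $\beta\in\mathbb T^s$ as a parameter, seek
$$\theta=(\psi,\beta)+\vartheta(\psi),\qquad I=I(\omega)+Y(\psi),\qquad\langle\vartheta\rangle=0,$$
where $\vartheta,Y$ are formal series in $\varepsilon$ without constant term, solving
$$(\omega,0)+\partial_\omega\vartheta=\partial_IH,\qquad\partial_\omega Y=-\partial_\theta H+\langle\partial_\theta H\rangle .$$
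At order $k$, the second equation determines $Y_k-\langle Y_k\rangle$. The mean of the first determines $\langle Y_k\rangle$, because $h''$ is invertible. Its other modes determine $\vartheta_k$. All coefficients are real analytic in $(\psi,\beta)$.

Evaluate the action on this solution:
$$V(\beta,\varepsilon)=\big\langle H-I\cdot((\omega,0)+\partial_\omega\vartheta)\big\rangle=\text{const}+\varepsilon f_0(\beta)+O(\varepsilon^2).$$
Integration by parts shows that the first variation of the action there is $\langle\partial_\theta H\rangle\cdot\langle\delta\theta\rangle$. Invariance under translations of $\psi$ gives $\langle\partial_\alpha H\rangle=0$. Varying $\beta$ gives $\langle\partial_\beta H\rangle=\partial_\beta V$.

Call a real formal series $\beta(\varepsilon)=\sum_{k\ge0}\beta_k\varepsilon^{k/p}$, taken modulo $2\pi\mathbb Z^s$, a *branch* if $\partial_\beta V(\beta(\varepsilon),\varepsilon)=0$. Each branch gives a formal invariant torus.

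**Proposition 6.** *There are at least $s+1$ branches. Every strict local extremum of $f_0$ is the initial point of a branch.*

*Proof.* Put $\varepsilon=\tau^{2p}$, with $p$ chosen below. A tilde denotes a smooth function with a given Taylor series in $\tau$; such functions exist by Borel's lemma.

**An inequality.** Let $e(\beta,\tau)$ be a formal series in $\tau$, divisible by $\tau$, with coefficients analytic on $\mathbb T^s$. Suppose $e$ vanishes on every real formal arc through $(\beta_*,0)$ on which $\partial_\beta V$ vanishes. We claim there is $m$ such that, for each $k$,
$$|\tilde e|^{2m+1}\le C_k\big(|\partial_\beta\tilde V|+|\tau|^k\big)\quad\text{near }(\beta_*,0).\tag{16}$$

By the formal real Nullstellensatz, there is $m$ with $\operatorname{ord}\partial_\beta V\le2m\operatorname{ord}e$ on every real formal arc through that point. Let $e^{(k)},V^{(k)}$ be the truncations modulo $\tau^k$; they are analytic. Suppose the semianalytic set
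$$|e^{(k)}|^{4m+2}>|\partial_\beta V^{(k)}|^2+\tau^{2k}$$
accumulates at $(\beta_*,0)$. By curve selection it contains an analytic arc issuing from that point. On the arc, $o=\operatorname{ord}e^{(k)}$ is finite and positive, and both $\tau^k$ and $\partial_\beta V^{(k)}$ have order at least $(2m+1)o$. Then $\operatorname{ord}e=o$ and $\operatorname{ord}\partial_\beta V\ge(2m+1)o$, a contradiction. This proves (16).

An arc with $\tau\ne0$ can be reparametrized so that $\tau=\pm t^l$. If $\partial_\beta V$ vanishes on it, it defines a branch. So if no branch starts at $\beta_*$, we may take $e=\tau$ and $k=2m+2$ in (16). This gives
$$|\partial_\beta\tilde V|\ge c|\tau|^{2m+1}\quad\text{near }(\beta_*,0).\tag{17}$$
Every neighbourhood of a strict local extremum of $f_0$ contains a critical point of $\tilde V(\cdot,\tau)$ for small $\tau$. This is incompatible with (17), and the second assertion follows.

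**The count.** Suppose there are only $n_0\le s$ branches $\beta^j$. Choose $p$ so that all are series in $\varepsilon^{1/p}=\tau^2$, and let $v_j(\tau)$ be the value of $V$ along $\beta^j$.

Let $A\subset A'$ be the unions of the open balls of radii $\rho$ and $2\rho$ about the distinct points $\beta^j(0)$. For small $\rho$, the set $A'$ is contractible within $\mathbb T^s$. By (17) and compactness, there is $k_0$ such that
$$|\partial_\beta\tilde V|\ge\varsigma:=\tau^{k_0}\quad\text{off }A,\text{ for small }\tau>0 .$$
The same argument with smaller balls shows that the critical points of $\tilde V(\cdot,\tau)$ approach the points $\beta^j(0)$ as $\tau\to0$. At these points apply (16) with $e=\tau\prod_j(V-v_j)$. It follows that, for every $k$, each critical value is within $O(\tau^k)$ of some $\tilde v_j$. So for small $\tau$ the critical values lie in at most $n_0$ disjoint open intervals $(a,b)$, each shorter than $\rho\varsigma$.

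Flow the set $\{\tilde V\le b\}$ by $-\partial_\beta\tilde V$ for time $\rho/\varsigma$. Along a trajectory that avoids $A$, or that goes from $A$ out of $A'$, the value drops by at least $\rho\varsigma$. So the image lies in $\{\tilde V\le a\}\cup A'$.

Hence the Lusternik–Schnirelmann category in $\mathbb T^s$ of the sublevel sets increases by at most one across each interval. It does not change between the intervals. Thus $s+1=\operatorname{cat}\mathbb T^s\le n_0$, a contradiction. ∎

### Proof of Theorem A

Put $\varepsilon=\eta^2$, $\theta=(\psi,0)+u^{(1)}$ and $I=I(\omega)+\eta u^{(2)}$. The invariance equations take the form (1), with
$$X=\Big(\frac{\partial_IH-(\omega,0)}\eta,\ -\partial_\theta f\Big).$$
This is analytic at $\eta=0$ because $h'(I(\omega))=(\omega,0)$. Let $U$ contain $\{0\}\times[0,2\pi]^s\times\{0\}$. Each branch gives a formal solution of (1), and the mean of its $\beta$-component is that branch.

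Almost every $\omega_0\in O$ lies in $DC_\gamma\setminus N_\gamma$ for some $\gamma=1/k$. Apply Theorem B to $s+1$ distinct branches at $\omega_0$. Their distinctness modulo $2\pi\mathbb Z^s$ is witnessed by finitely many coefficients. By (c), we may therefore arrange that the asymptotic expansions of $\beta_0$ for the $s+1$ families are pairwise distinct for all $\omega\in B\cap DC_\gamma$, after shrinking $B$.

For each such $\omega$ and small $\eta$, the values of $\beta_0$ are then distinct. Off the exceptional sets, (a) gives surviving tori, after a translation of $\psi$ that makes $\langle a\rangle=0$. The tori are distinct, because two parametrizations of one torus differ by a translation of $\psi$ and so have the same $\beta_0$. With (b), this proves part 2.

By dominated convergence, the set of $\omega\in B\cap DC_\gamma$ where two values of $\beta_0$ coincide has measure tending to zero with $\eta$. By (b), so do the exceptional sets. Countably many sets $B\cap DC_\gamma$ cover almost all of $O$, and finitely many cover it up to arbitrarily small measure. This proves part 1.

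For part 3, apply Theorem B to a branch starting at $\beta_*$. By (c), the limit of $\beta_0$ can be placed arbitrarily close to $\beta_*$. This limit is a critical point of $f_0$, because $\partial_\beta f$ has mean zero on every invariant torus. A strict local extremum of an analytic function is an isolated critical point, by curve selection. So the limit is $\beta_*$. ∎
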